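\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*)}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{question}{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Nb}{\mathbb N}
\newcommand{\Zb}{\mathbb Z}
\newcommand{\Cb}{\mathbb C}
\newcommand{\trE}{\operatorname{tr}_E}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
We prove that a minimal action of a countable exact nonamenable group on a compact metrisable space has a pure reduced crossed product whenever it has a free finite-dimensional factor. The space itself may be infinite-dimensional, and nothing is assumed about dynamical comparison, invariant measures, or the geometry of the group. The crossed product is therefore either purely infinite or has stable rank one and strict comparison, and it is selfless if the action is uniquely ergodic. The statement fails for every infinite amenable group, so it characterises nonamenability among infinite exact groups.
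\end{abstract}

\title{Nonamenability and pureness of crossed products in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two things can stand between a free minimal action $G\curvearrowright X$ and strict comparison of its crossed product. The first is topological. Giol and Kerr \cite{GioKer10} found minimal homeomorphisms whose orbits carry so many independent parameters that characteristic classes obstruct comparison. The Phillips--Toms conjecture predicts that, for amenable groups, this failure is measured exactly by mean dimension; a proof for $\Zb$ is given in \cite{Ope26}. The second is combinatorial. The usual arguments move one open set into another by group elements, and so require dynamical comparison. Glasner and Liu \cite{GlaLiu26} showed that Cantor actions of amenable groups always have this property, while Boldrini and Prasad \cite{BolPra26} showed that minimal Cantor actions of $F_\infty$ need not.

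For nonamenable groups, the nuclear case of topologically amenable Cantor actions is now understood \cite{EleTim26,LiuMaWu26}. Much less is known when there is an invariant measure, in which case the crossed product is not nuclear. Bell, Geffen, and Kerr \cite{BelGefKer25} proved stable rank one for generic actions in certain classes of Cantor actions of free products. Bell \cite{Bel26} then proved complete selflessness for strictly ergodic Cantor actions with dynamical comparison, for groups with Ozawa's property PHP \cite{Oza25}. His criterion has since been applied to certain almost periodic actions \cite{Toy26}.

Each of these nonnuclear results assumes a free product decomposition or a ping-pong property of the group, together with a strong hypothesis on the action. They leave open whether the regularity comes from this geometry or from nonamenability alone. They also do not address the topological obstruction, which can only appear in infinite dimensions. Our main result shows that, for exact groups, nonamenability removes both obstructions.

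\begin{thmx}\label{T:main}
Let $G$ be a countable exact nonamenable group, and let $G\curvearrowright X$ be a minimal action on a compact metrisable space of any dimension. Suppose that the action factors onto a free action on a finite-dimensional space. Then $C(X)\rtimes_\lambda G$ is pure and has strict comparison with respect to its traces. It is purely infinite if $X$ carries no invariant probability measure, and has stable rank one otherwise.
\end{thmx}

The hypothesis on the factor puts no bound on the fibres, which may be infinite products of spheres or cubes. The group need not be C$^*$-simple or contain a free subgroup; for example, the theorem applies to $\Zb\wr F_2$. For these actions it answers the stable rank question in \cite[Question~6.3.1]{Gar26}. In the monotracial case we obtain the following.

\begin{corx}\label{C:selfless}
In the setting of Theorem~\ref{T:main}, if the action is uniquely ergodic then $C(X)\rtimes_\lambda G$ is selfless. If moreover the action factors onto a Cantor action, then the crossed product has real rank zero.
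\end{corx}

Nonamenability is exactly the right hypothesis. In Section~\ref{S:examples} we carry out the Giol--Kerr construction over an arbitrary free minimal Cantor action. For exact groups, the resulting crossed product has strict comparison if and only if the group is nonamenable.

\begin{thmx}\label{T:char}
Let $G$ be a countably infinite exact group, and let $G\curvearrowright Y$ be any free minimal Cantor action. The following are equivalent.
\begin{enumerate}
\item $G$ is nonamenable.
\item Every minimal metrisable extension of $Y$ has a pure reduced crossed product.
\item Every minimal metrisable extension of $Y$ has a reduced crossed product with strict comparison.
\end{enumerate}
\end{thmx}

The hypothesis on the factor can always be arranged by a modification over a meagre set.

\begin{corx}\label{C:almost}
Every free minimal action of a countable exact nonamenable group on a compact metrisable space has a minimal almost one-to-one extension whose reduced crossed product is pure.
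\end{corx}

The proof of Theorem~\ref{T:main} builds the operator which implements a comparison along a \emph{forest of cliques} in the orbits. Nonamenability provides such forests, with large degree and no short cycles, outside a set of small measure. Exactness allows us to ignore the long cycles. The forest depends only on the factor. The dimension of $X$ is then neutralised by the pigeonhole principle: in a large clique, almost every point has partners at which the elements being compared look nearly the same, and we connect it only to those. The points without partners form a small open subset of $X$. A second forest absorbs this set up to a small subset of the factor, which we absorb in turn by rounding a fractional matching.

Several ingredients have precedents. Splitting an operator on a tree into creation and annihilation parts goes back to Haagerup and Pisier \cite{HaaPis93} and underlies \cite{Oza25}. Our lower bound is modelled on the comparison estimate of Gould and Robert \cite{GouRob26} for operator-valued semicircular elements. We flatten diagonals with a Fourier matrix, as in \cite{Bel26}. Large-degree random forests in nonamenable groups appear in \cite{GabLyo09,Tho16}, and rounding matchings along cycles is a standard device in measurable combinatorics; see \cite{BowKunSab21}.

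We have not been able to remove exactness or the hypothesis on the factor. In particular, we say nothing about the trivial action, that is, about whether every C$^*$-simple group is selfless. Nor do our results contain those of \cite{Bel26}, which allow nonfree actions and nonexact groups and give complete selflessness.

Section~\ref{S:prelim} contains preliminaries. Section~\ref{S:clopen} treats small clopen sets, and Section~\ref{S:forest} constructs the forests. Section~\ref{S:modulo} proves comparison up to a small error, and Section~\ref{S:main} deduces Theorem~\ref{T:main} and its corollaries. Section~\ref{S:examples} contains the examples and the proof of Theorem~\ref{T:char}.

\section{Preliminaries}\label{S:prelim}

\begin{notation}
The group $G$ is countably infinite, with identity $e$, and all spaces acted on are compact and metrisable. In Sections~\ref{S:prelim}--\ref{S:main}, $G\curvearrowright X$ is free and minimal and $A=C(X)\rtimes_\lambda G$. We write $(s\cdot f)(x)=f(s^{-1}x)$ and $\nu(f)=\int f\,d\nu$. The set $M_G(X)$ of invariant probability measures may be empty, in which case conditions on its members are vacuous. For $K\subseteq G$, a set $B$ is \emph{$K$-free} if $sB\cap B=\emptyset$ for all $s\in K\setminus\{e\}$.
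\end{notation}

\subsection{Crossed products as operators on orbits}
The algebra $A$ is simple and infinite-dimensional. Its tracial states are the maps $\nu\circ E$, where $\nu\in M_G(X)$ and $E:A\to C(X)$ is the canonical expectation. For $a\in M_k(A)$ put $\trE(a)=\sum_jE(a_{jj})$. Traces are extended to matrices without normalisation, so the trace associated with $\nu$ takes the value $\nu(\trE(a))$ at $a$.

On each orbit we represent $A$ on $\ell^2(Gz)$ by $f\delta_v=f(v)\delta_v$ and $u_s\delta_v=\delta_{sv}$. These representations are jointly faithful. Matrices over $A$ act on $\ell^2(Gz)\otimes\Cb^k$, with basis $\delta_{v,j}$, and the diagonal entry of $a$ at $\delta_{v,j}$ is $E(a_{jj})(v)$.

For finite $S\subseteq G$, a matrix has \emph{propagation in $S$} if its entries have the form $\sum_{s\in S}f_su_s$. Such matrices correspond to kernels that are supported on the pairs $(sv,v)$, $s\in S$, and are continuous in $v$ for each $s$. If $Y$ is a free factor of $X$, the factor map is bijective on orbits, and we regard $C(Y)$ as a subalgebra of $C(X)$.

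\subsection{Cuntz comparison}
We write $\precsim$ for Cuntz subequivalence and $d_\tau(a)=\lim_n\tau(a^{1/n})$. We use freely that $a+b\precsim a\oplus b$, with equivalence if $ab=0$, and that $\|a-b\|\le\eps$ implies $(a-\eps)_+\precsim b$. By Glimm's lemma, every nonzero hereditary subalgebra of $M_k(A)$ contains arbitrarily many pairwise orthogonal, Cuntz equivalent, nonzero positive elements.

We say that $A$ has \emph{strict comparison with respect to its traces} if $a\precsim b$ whenever $a,b\in M_k(A)_+$, $b\ne0$, and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. When $T(A)=\emptyset$ this says that $A$ is purely infinite. A C$^*$-algebra is \emph{pure} if its Cuntz semigroup is almost unperforated and almost divisible. We will apply the following results.

\begin{thm}\label{T:known}
Let $B$ be a separable, simple, unital, infinite-dimensional C$^*$-algebra with strict comparison with respect to its traces.
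\begin{enumerate}
\item $B$ is pure \cite{Thi26}, and its quasitraces are traces \cite[Theorem~3.6]{NgRob16}.
\item If $T(B)\neq\emptyset$, then $B$ has stable rank one \cite[Corollary~1.3]{Lin25}.
\item If $B$ has a unique tracial state, then $B$ is selfless \cite[Theorem~1.1]{Rob26}.
\end{enumerate}
\end{thm}

The next lemma sets aside a part of $b$ in which errors can be absorbed.

\begin{lemma}\label{L:reserve}
Let $a,b\in M_k(A)_+$ satisfy $b\ne0$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(A)$. Let $\eps>0$ and $a_0=(a-\eps)_+$. There are positive contractions $a_1,b_1,r\in M_k(A)$, with $b_1$ and $r$ nonzero, such that
\[
a_1a_0=a_0,\qquad b_1\oplus r\precsim b,\qquad \tau(a_1)<\tau(b_1)\quad(\tau\in T(A)).
\]
\end{lemma}

\begin{proof}
Put $a_1=\min(1,a/\eps)$. By lower semicontinuity there is $\gamma>0$ with $d_\tau(b)-\tau(a_1)>\gamma$ for all $\tau$. Choose more than $\max(1,k/\gamma)$ orthogonal, Cuntz equivalent positive elements of norm one in $\overline{bM_k(A)b}$, and let $c,c'$ be two of them. Then $d_\tau(c)<\gamma$. Put
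\[
c_1=\min(1,2c),\qquad r=(c-\tfrac12)_+,\qquad b_0=(1-c_1)b(1-c_1).
\]
The elements $b_0$ and $r$ are orthogonal and lie in $\overline{bM_k(A)b}$, so $b_0\oplus r\precsim b$. Also $b_0\ne0$, because $c'b_0c'=c'bc'\neq0$. Since $b\le2b_0+2c_1bc_1$, we have $d_\tau(b_0)\ge d_\tau(b)-d_\tau(c)>\tau(a_1)$. By compactness of $T(A)$, we may take $b_1=(b_0/\|b_0\|)^{1/n}$ for large $n$.
\end{proof}

\begin{lemma}\label{L:sparse}
For every nonzero $r\in M_k(A)_+$ there is a finite set $K\subseteq G$ such that $\psi\precsim r$ whenever $\psi\in C(X)_+$ and $\{\psi>0\}$ is $K$-free.
\end{lemma}

\begin{proof}
Passing to a diagonal entry and rescaling, assume that $r\in A$ and $\|E(r)\|=1$. Choose $r_0$ of finite propagation with $\|r-r_0\|\le1/4$. By freeness there is $\chi\in C(X,[0,1])$, equal to $1$ at a point where $E(r)=1$, with $\chi r_0\chi=\chi^2E(r_0)$. Then $h=(\chi^2E(r)-\frac12)_+$ is nonzero and $h\precsim r$.

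By minimality, $\sum_{s\in S}s^{-1}\cdot h$ is strictly positive for some finite $S$. Let $K=S^{-1}S$. If $\{\psi>0\}$ is $K$-free and $y=\sum_{s\in S}u_s\psi$, then $y^*hy=\psi^2\sum_{s\in S}s^{-1}\cdot h$. Hence $\psi\precsim h$.
\end{proof}

\subsection{Fractional transport}
Inequalities between integrals can be converted into pointwise inequalities. This is a version of Tarski's theorem for continuous functions.

\begin{lemma}\label{L:transport}
Let $G\curvearrowright Z$ be an action, and let $f,g\in C(Z)_+$ with $g$ strictly positive. Suppose that $\nu(f)<\nu(g)$ for all $\nu\in M_G(Z)$. Then there is a finite partition of unity $(h_s)_{s\in S}$ in $C(Z)$, indexed by a subset of $G$, with
\[
\sum_{s\in S}s\cdot(h_sf)<g\quad\text{everywhere.}
\]
If $Z$ is zero-dimensional, the $h_s$ may be taken locally constant.
\end{lemma}

\begin{proof}
The functions $\sum_ss\cdot(h_sf)$ form a convex set $\mathcal C$. If the conclusion fails, the Hahn--Banach theorem gives a probability measure $m$ with $m(\phi)\ge m(g)$ for all $\phi\in\mathcal C$. Let $m_0$ be the greatest lower bound of the translates of $m$. It is invariant, and $m_0\le m$.

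For a fixed finite $S$, the infimum of $\sum_{s\in S}m(s\cdot(h_sf))$ over Borel partitions of unity is the integral of $f$ against $\bigwedge_{s\in S}s^{-1}m$. By regularity, continuous partitions of unity give the same infimum. Letting $S$ increase, we obtain $m_0(f)\ge m(g)>0$. So $m_0\neq0$ and $m_0(f)\ge m_0(g)$, a contradiction. The last assertion follows by approximation.
\end{proof}

Given a finite partition of unity $(h_s)_{s\in S}$ in $C(X)$, the column $w=(u_sh_s^{1/2}\otimes1_k)_{s\in S}$ is an isometry. We call the $*$-homomorphism $a\mapsto waw^*$ from $M_k(A)$ to $M_{k|S|}(A)$ \emph{spreading along $(h_s)$}. It preserves Cuntz classes and traces, and
\begin{equation}\label{E:spread}
\trE(waw^*)=\sum_{s\in S}s\cdot\big(h_s\trE(a)\big).
\end{equation}

\subsection{Exactness}
Exactness enters only through the following form of operator norm localisation (cf.\ \cite{Sak14}). Call a set of matrices over $A$ \emph{uniformly local} if it is bounded and, for each $\eta>0$, there is a finite $S$ such that every member is within $\eta$ of a matrix with propagation in $S$.

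\begin{lemma}\label{L:local}
Let $G$ be exact, let $\mathcal T\subseteq M_k(A)$ be a uniformly local set of self-adjoint elements, and let $\eps>0$. There is a finite set $\Omega\subseteq G$ with the following property. If $T\in\mathcal T$ and $\langle T\xi,\xi\rangle\ge c\|\xi\|^2$ for every vector $\xi$ supported in a set $\Omega v$, $v\in X$, then $T\ge c-\eps$.
\end{lemma}

\begin{proof}
Exact groups have property A \cite{Oza00}. So, given a finite $S$ and $\delta>0$, there are a finite $\Omega$ and nonnegative unit vectors $\zeta_t\in\ell^2(\Omega^{-1}t)$, $t\in G$, with $\langle\zeta_{st},\zeta_t\rangle\ge1-\delta$ for all $s\in S$. Identify an orbit with $G$ and put $\chi_{t'}(t)=\zeta_t(t')$. Then $\chi_{t'}$ is supported in $\Omega t'$, and $\sum_{t'}\chi_{t'}^2=1$.

The unital completely positive map $\Theta(T)=\sum_{t'}\chi_{t'}T\chi_{t'}$ multiplies the $(st,t)$ entry of $T$ by $\langle\zeta_{st},\zeta_t\rangle$. Hence $\|\Theta(T_0)-T_0\|\le\delta|S|\|T_0\|$ if $T_0$ has propagation in $S$. For suitable $S$ and $\delta$ we therefore have $\|\Theta(T)-T\|\le\eps$ for all $T\in\mathcal T$. The hypothesis on $T$ gives $\Theta(T)\ge c$.
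\end{proof}

\section{Comparison of small clopen sets}\label{S:clopen}

In Sections~\ref{S:clopen}--\ref{S:modulo}, we fix a free Cantor action $G\curvearrowright Y$ which is a factor of $X$. For every finite $K\subseteq G$, the space $Y$ has a finite partition into $K$-free clopen sets.

Without dynamical comparison, we cannot expect to match a small clopen set into a given one. However, a fractional matching can always be rounded until it has no short cycles, and this is enough for Cuntz comparison.

\begin{prop}\label{P:clopen}
Let $G$ be exact and let $V\subseteq Y$ be nonempty and clopen. There is $\delta>0$ such that $1_W\precsim1_V$ for every clopen $W\subseteq Y$ satisfying $\nu(W)<\delta$ for all $\nu\in M_G(Y)$.
\end{prop}

\begin{proof}
\textit{Step 1: a fractional matching.}
By minimality there is a locally constant map $\sigma$ from $Y$ to a finite set $S_0\subseteq G$ with $\sigma(y)y\in V$ for all $y$. Let $\delta=1/(4|S_0|)$. Given $W$, apply Lemma~\ref{L:transport} to $f=1_W$ and $g=\delta$, obtaining locally constant functions $h_s$. For $v\in W$ and $u\in V$, put
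\[
p(u,v)=\sum\{h_s(v):\sigma(sv)sv=u\}.
\]
The map $y\mapsto\sigma(y)y$ is at most $|S_0|$-to-one, so
\begin{equation}\label{E:marginals}
\sum_up(u,v)=1,\qquad \sum_vp(u,v)\le\frac14 .
\end{equation}
There is a finite $S\subseteq G$ such that $p(u,v)=0$ unless $u\in Sv$, and each function $v\mapsto p(sv,v)$ is locally constant.

For any weights $p$ with these properties, let $x_p=1_Vx_p1_W\in A$ have kernel $p(u,v)^{1/2}$, and put $T_p=x_p^*x_p+(1-1_W)$. The set of all such $T_p$ is uniformly local. Let $\Omega$ be given by Lemma~\ref{L:local} with $\eps=1/18$.

\smallskip\noindent\textit{Step 2: rounding.}
Regard $p$ as a weighted bipartite graph on disjoint copies of $W$ and $V$, whose edges are the pairs of positive weight. There is a finite $K\subseteq G$ such that every possible cycle of length at most $2|\Omega|$ through $y\in W$ has its vertices in $Ky$. Such a cycle is described by its base point $y$ and its \emph{shape}, a tuple of elements of $K$. Partition $Y$ into finitely many $K^{-1}K$-free clopen sets $Y_i$.

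Go through the finitely many pairs consisting of an index $i$ and a shape. For each $y\in Y_i$ at which the current graph has a cycle of that shape, let $t$ be the least weight of an even-numbered edge of the cycle. Subtract $t$ from the even-numbered edges and add $t$ to the others. The cycles treated at one stage are disjoint. The operation preserves \eqref{E:marginals} and local constancy, creates no edges, and destroys the cycles treated. At the end, the graph has no cycle of length at most $2|\Omega|$. Denote the final weights again by $p$.

\smallskip\noindent\textit{Step 3: the estimate on a forest.}
Let $\xi$ be supported in $W\cap\Omega y$. The edges whose $W$-endpoint lies in $\Omega y$ form a finite forest. Choose a root in each component. Then $x_p\xi=\Lambda\xi+R\xi$, where $\Lambda$ uses the edges whose $W$-endpoint is the parent and $R$ uses those whose $W$-endpoint is the child.

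Each vertex has at most one parent. Thus the edges used by $\Lambda$ have distinct $V$-endpoints. At each $v\in W\cap\Omega y$ they omit at most one edge, of weight at most $1/4$. So $\|\Lambda\xi\|^2\ge\frac34\|\xi\|^2$. The edges used by $R$ have distinct $W$-endpoints, so $\|R\xi\|^2\le\frac14\|\xi\|^2$ by \eqref{E:marginals} and the Cauchy--Schwarz inequality. Hence $\|x_p\xi\|\ge\frac13\|\xi\|$.

Lemma~\ref{L:local} now gives $T_p\ge1/18$. Therefore $1_W\le18\,x_p^*1_Vx_p$, and $1_W\precsim1_V$.
\end{proof}

\section{Nonamenability and forests of cliques}\label{S:forest}

\subsection{Clique systems}

\begin{df}
Let $L,m\in\Nb$ and let $S\subseteq G$ be finite. A \emph{clique system} with $m$ types and shapes in $S^L$ is a finite family of triples $(B,\iota,t)$, where $B\subseteq Y$ is clopen, $\iota\in\{1,\dots,m\}$, and $t\in S^L$. Each triple and each $w\in B$ determine a \emph{clique} of type $\iota$, with centre $w$ and vertices $t_1w,\dots,t_Lw$. Cliques with different triples or centres are regarded as distinct. We write $\deg_\iota(v)$ for the number of occurrences of $v$ as a vertex of a clique of type $\iota$.

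Let $F\subseteq G$ be finite and symmetric, with $e\in F$. An \emph{$F$-cycle of length $q\ge1$} consists of distinct cliques $Q_1,\dots,Q_q$, together with vertices $v_r,v_r'$ in two different positions of each $Q_r$, such that $v_{r+1}\in Fv_r'$ for all $r$ modulo $q$.
\end{df}

In particular, if there are no $F$-cycles of length one, then each clique has $L$ distinct vertices. A clique system lifts to the orbits of $X$. For $\nu\in M_G(Y)$, invariance gives
\begin{equation}\label{E:degree}
\nu(\deg_\iota)=L\sum_{(B,\iota,t)}\nu(B).
\end{equation}

\begin{lemma}\label{L:root}
Let $\mathcal K$ be a finite family of cliques containing no $F^2$-cycle. Then we can choose a \emph{root} among the vertices of each clique so that the remaining vertices, called \emph{leaves}, are $F$-separated: if $v$ is a leaf of $Q$, $v'$ is a leaf of $Q'$, and $v'\in Fv$, then $Q=Q'$ and $v=v'$.
\end{lemma}

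\begin{proof}
Call a vertex $v$ of $Q$ \emph{crowded} if another clique of $\mathcal K$ has a vertex in $Fv$. We claim that some clique has at most one crowded vertex.

If not, we can choose cliques $Q_1,Q_2,\ldots$ and distinct crowded vertices $v_r,v_r'$ of $Q_r$ such that $Q_{r+1}\ne Q_r$ and $v_{r+1}\in Fv_r'$. Let $Q_r=Q_q$, with $q<r$, be the first repetition; then $r\ge q+2$. If $v_r\ne v_q'$, then $Q_q,\dots,Q_{r-1}$ is an $F$-cycle, on replacing $v_q$ by $v_r$. If $v_r=v_q'$, then $v_{q+1}\in F^2v_{r-1}'$, so $Q_{q+1},\dots,Q_{r-1}$ is an $F^2$-cycle. This proves the claim.

Root such a clique at its crowded vertex, or anywhere if it has none. Its leaves are $F$-separated from each other and from all vertices of the other cliques. Remove it and apply induction.
\end{proof}

\subsection{Derandomisation}
The following lemma is a topological counterpart of the Ab\'ert--Weiss theorem \cite{AbeWei13}. It is proved by the method of conditional expectations, which was used in continuous combinatorics in \cite{Ber23}.

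\begin{lemma}\label{L:derandom}
Let $\mathcal A$ be a finite probability space, let $K\subseteq G$ be finite, and let $c:\mathcal A^K\to[0,1]$ have expectation $\bar c$ for the product measure. There is a locally constant map $\omega:Y\to\mathcal A$ such that
\[
\int_Yc\big((\omega(sy))_{s\in K}\big)\,d\nu(y)\le\bar c\qquad\text{for all }\nu\in M_G(Y).
\]
\end{lemma}

\begin{proof}
Partition $Y$ into $KK^{-1}$-free clopen sets $Y_1,\dots,Y_n$, so that each set $Ky$ meets each $Y_i$ at most once. We define $\omega$ on these sets in turn. Let $c_i(y)$ be the conditional expectation of $c((\omega(sy))_s)$ when the labels on $Y_1\cup\dots\cup Y_i$ have been fixed and the others are independent and random. Thus $c_0=\bar c$.

For $v\in Y_i$ and $s\in K$, the only label on $Y_i$ that affects $c_i(s^{-1}v)$ is $\omega(v)$, and the average of $c_i(s^{-1}v)$ over this label is $c_{i-1}(s^{-1}v)$. Let $\omega(v)$ be the first element, in a fixed ordering of $\mathcal A$, for which
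\[
\sum_{s\in K}(c_i-c_{i-1})(s^{-1}v)\le0.
\]
This choice is locally constant. The function $c_i-c_{i-1}$ is supported on the disjoint sets $s^{-1}Y_i$, $s\in K$. So $\nu(c_i)\le\nu(c_{i-1})$ for every invariant $\nu$, and hence $\nu(c_n)\le\bar c$.
\end{proof}

The next proposition is the only place where nonamenability is used. It is essential that $S$ does not depend on $N$.

\begin{prop}\label{P:forest}
Let $G$ be nonamenable, let $F\subseteq G$ be finite and symmetric with $e\in F$, and let $L,m\in\Nb$ and $0<\eps<1$. For every sufficiently large $d\in\Nb$ there is a finite $S\subseteq G$ with the following property. For every $N\in\Nb$ there is a clique system with $m$ types and shapes in $S^L$ such that
\begin{enumerate}
\item there is no $F$-cycle of length at most $N$;
\item $\deg_\iota\le d$ everywhere, for each type $\iota$;
\item $\nu(\deg_\iota)\ge(1-\eps)d$ for each type $\iota$ and each $\nu\in M_G(Y)$.
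\end{enumerate}
\end{prop}

\begin{proof}
Put $n=\lfloor(1-\eps/2)d/L\rfloor$. By Kesten's criterion there is a finitely supported probability measure $\mu$ on $G$ for which $\rho=\|\lambda(\mu)\|$ is as small as we like. Let $S$ be its support. Independently at each point $w$ of an orbit, choose $n$ cliques of each type with centre $w$, all entries of their shapes being independent with law $\mu$. Call a clique of type $\iota$ \emph{bad} if it lies on an $F$-cycle of length at most $N$, or if $\deg_\iota>d$ at one of its vertices.

\smallskip\noindent\textit{Step 1: cycles.}
Fix a clique $Q_1$ with centre $w_1$. To specify a possible $F$-cycle of length $q$ through it, we first choose the indices of the other cliques among the $mn$ at their centres, two positions in each clique, and elements $f_1,\dots,f_q\in F$. There are at most $(mnL^2|F|)^q$ choices.

Given also the centres $w_2,\dots,w_q$, the cycle is present when $t_{r+1}w_{r+1}=f_rt_r'w_r$ for all $r$. Here $t_r,t_r'$ are the chosen entries of the shape of $Q_r$. These $2q$ entries are independent. The probability is therefore
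\[
\prod_{r=1}^q\big\langle\lambda(\mu)^*\lambda(f_r)\lambda(\mu)\delta_{w_r},\delta_{w_{r+1}}\big\rangle .
\]
Summing this expression over all $w_2,\dots,w_q$ gives a diagonal coefficient of a product of $q$ operators of norm at most $\rho^2$. So $Q_1$ lies on an $F$-cycle with probability at most
\[
\sum_{q\ge1}(mnL^2|F|\rho^2)^q.
\]
Given $d$, we choose $\mu$ so that this is at most $\eps/(8m)$. The choice does not involve $N$.

\smallskip\noindent\textit{Step 2: degrees.}
Condition on the shape of a clique of type $\iota$. At any of its vertices, $\deg_\iota$ is at most $L$ plus a sum of independent indicators whose mean and variance are at most $nL\le(1-\eps/2)d$. By Chebyshev's inequality, one of its vertices has $\deg_\iota>d$ with probability at most $Ld/(\eps d/2-L)^2$. For large $d$ this is at most $\eps/(8m)$.

\smallskip\noindent\textit{Step 3: deletion.}
Let $c$ be the proportion of bad cliques among those centred at $y$. It depends only on the choices made on $Ky$, for some finite $K$, and its expectation is at most $\eps/(4m)$. By Lemma~\ref{L:derandom} we can make the choices in a locally constant way, with $\nu(c)\le\eps/(4m)$ for all $\nu\in M_G(Y)$.

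Delete the bad cliques. What remains is a clique system satisfying (i) and (ii). At least $n-mn\,c(y)$ cliques of each type remain at the centre $y$. So \eqref{E:degree} gives $\nu(\deg_\iota)\ge nL(1-\eps/4)$, which is at least $(1-\eps)d$ for large $d$.
\end{proof}

\section{Comparison modulo small sets}\label{S:modulo}

In this section $G$ is exact and nonamenable. The following proposition is the core of the paper. Its error term lives on whichever of $X$ and $Y$ carries the bounds on the diagonals, and we will use both cases.

\begin{prop}\label{P:modulo}
Let $a\in M_k(A)$ and $b\in M_l(A)$ be positive contractions, and let $a_0\in M_k(A)_+$ satisfy $aa_0=a_0$. Let $Z$ be either $X$ or $Y$. Suppose that $\alpha_1,\dots,\alpha_k,\beta_1,\dots,\beta_l\in C(Z)_+$ satisfy
\[
E(a_{jj})\le\alpha_j,\qquad E(b_{ii})\ge\beta_i,\qquad \sum_j\alpha_j<\sum_i\beta_i\quad\text{everywhere.}
\]
Then for every $\eps>0$ there is $h\in C(Z,[0,1])$ such that $\nu(h)<\eps$ for all $\nu\in M_G(Z)$ and
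\[
a_0\precsim b\oplus\big((h-\tfrac12)_+\otimes1_k\big).
\]
\end{prop}

\begin{proof}
\textit{Step 1: constants.}
Put
\[
\beta=\sum_i\beta_i,\qquad \beta_*=\min\beta>0,\qquad \kappa=\max\Big(\sum_j\alpha_j/\beta\Big)^{1/2}<1,\qquad \theta=\frac{1-\kappa}8.
\]
Choose $\eta>0$ with
\begin{equation}\label{E:eta}
3l\eta/\beta_*\le\theta/2,\qquad \kappa^2+k\eta(1+2/\beta_*)\le(\kappa+\theta)^2 .
\end{equation}
Choose a finite symmetric set $F\ni e$ such that $a$ and $b$ are within $\eta$ of matrices with propagation in $F$. Choose a partition of unity $\phi_1,\dots,\phi_M$ in $C(Z)$ such that all the functions $\beta_i$ and $\alpha_j/\beta$ vary by at most $\eta$ on each set $\{\phi_c>0\}$. Then choose an integer $L>2M$ and $\eps'\in(0,1)$ with
\begin{equation}\label{E:L}
kl(2M/L+\eps')<2\theta\eps .
\end{equation}
Apply Proposition~\ref{P:forest} to $F^2$, $L$, and $\eps'$, with the $kl$ pairs $(i,j)$ as types. Take $d$ large enough that also
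\begin{equation}\label{E:d}
1/d\le\theta/2,\qquad L/(d\beta_*)\le\theta^2 .
\end{equation}
This fixes $S$. Consider for the moment a clique system given by the proposition for an arbitrary $N$.

\smallskip\noindent\textit{Step 2: pairing similar points.}
For a clique $Q$ in an orbit of $Z$, put $m_c=\sum_{v\in Q}\phi_c(v)$. For $u,v\in Q$ define $P_Q(v,v)=0$ and
\[
P_Q(u,v)=\sum_{c=1}^M\frac{\phi_c(u)\phi_c(v)}{1+m_c}\qquad(u\ne v).
\]
The matrix $P_Q$ is symmetric, its row sums are at most $1$, and it depends continuously on the centre of $Q$. If $P_Q(u,v)>0$, then the values of each $\beta_i$ and each $\alpha_j/\beta$ at $u$ and $v$ differ by at most $\eta$. Moreover,
\begin{equation}\label{E:pigeon}
\sum_{u,v\in Q}P_Q(u,v)\ge\sum_{c=1}^M\frac{m_c^2-m_c}{1+m_c}\ge\sum_{c=1}^M(m_c-2)=L-2M .
\end{equation}
Define continuous functions on $Z$ by
\[
\sigma_{ij}(v)=\frac1d\sum_{\substack{Q\ni v\\ \text{of type }(i,j)}}\ \sum_{u\in Q}P_Q(u,v),\qquad \Delta=\sum_{i,j}(1-\sigma_{ij}).
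\]
The degree bound gives $0\le\sigma_{ij}\le1$. For $\nu\in M_G(Z)$, invariance together with \eqref{E:degree} and \eqref{E:pigeon} gives
\[
\nu(\sigma_{ij})\ge\frac{L-2M}{Ld}\,\nu(\deg_{(i,j)})\ge(1-2M/L)(1-\eps').
\]
Hence $\nu(\Delta)<2\theta\eps$ by \eqref{E:L}. Put $h=\min(1,\Delta/(2\theta))$ and $h_0=(\Delta-\theta)_+$. Then $\nu(h)<\eps$, and $h_0$ has the same open support as $(h-\frac12)_+$.

\smallskip\noindent\textit{Step 3: the operator.}
For a clique $Q$ of type $(i,j)$ in an orbit of $X$, let $x_Q$ send $\delta_{v,j}$, for $v\in Q$, to
\[
\sum_{u\in Q}\Big(\frac{P_Q(u,v)}{d\beta(v)}\Big)^{1/2}\delta_{u,i},
\]
and vanish on the other basis vectors. The sum $x=\sum_Qx_Q$ has a continuous kernel with propagation in $SS^{-1}$, so $x\in M_{l\times k}(A)$. Its norm has a bound independent of $N$, since the degrees are at most $d$. Thus the elements
\[
T=x^*bx+\frac k{\beta_*}(1-a^{1/2})^2+h_0\otimes1_k,
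\]
as $N$ and the clique system vary, form a uniformly local set. Let $\Omega$ be given by Lemma~\ref{L:local} for this set and the tolerance $\theta^2$. Now fix the clique system, taking $N=kld|\Omega|$.

\smallskip\noindent\textit{Step 4: the estimate on a forest.}
Let $\xi$ be supported in a set $\Omega z$. At most $N$ cliques meet this set, so they contain no $F^2$-cycle. Root them as in Lemma~\ref{L:root}, and decompose the sum of their operators $x_Q$ as $\Lambda+R+\Sigma$. Here $\Lambda$ consists of the entries going from a root to a leaf of its clique, $R$ of those going from a leaf to the root, and $\Sigma$ of those going from a leaf to a leaf. Then $x\xi=\Lambda\xi+R\xi+\Sigma\xi$.

Each leaf $v$ is a leaf of exactly one clique; write $(i(v),j(v))$ for its type. Since the leaves are $F$-separated, the compression of $b$ to the span of the vectors $\delta_{v,i(v)}$ is within $2\eta$ of its diagonal part. The same holds for $a$ and the vectors $\delta_{v,j(v)}$.

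\emph{The operator $\Sigma$.} It is a direct sum over the cliques, and each summand has squared Hilbert--Schmidt norm at most $L/(d\beta_*)$. By \eqref{E:d},
\begin{equation}\label{E:Sigma}
\|\Sigma\|\le\theta .
\end{equation}

\emph{The operator $\Lambda$.} Its range lies in the span of the vectors $\delta_{u,i(u)}$, and each of these coordinates receives a single entry. Hence $\|\Lambda\|^2\le l/\beta_*$. For $v\in\Omega z$, all but at most one of the cliques containing $v$ are rooted at $v$. Also $\beta_i(u)\ge\beta_i(v)-\eta$ whenever $P_Q(u,v)>0$. Therefore
\begin{align*}
\langle b\Lambda\xi,\Lambda\xi\rangle
&\ge\sum_{v,j}|\xi(v,j)|^2\sum_i\frac{\beta_i(v)}{\beta(v)}\Big(\sigma_{ij}(v)-\frac1d\Big)-3\eta\|\Lambda\xi\|^2\\
&\ge\sum_{v,j}|\xi(v,j)|^2\Big(1-\Delta(v)-\frac1d-\frac{3l\eta}{\beta_*}\Big).
\end{align*}
Using $\Delta\le\theta+h_0$ together with \eqref{E:eta} and \eqref{E:d}, we obtain
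\begin{equation}\label{E:Lambda}
\|b^{1/2}\Lambda\xi\|\ge(1-2\theta)\|\xi\|-\|h_0^{1/2}\xi\| .
\end{equation}

\emph{The operator $R$.} It vanishes off the span of the vectors $\delta_{v,j(v)}$, and sends each of them to a multiple of a single basis vector. So $RR^*$ is diagonal, and $\|R\|^2\le k/\beta_*$ by the symmetry of $P_Q$. For the same reason, $RaR^*$ is dominated by a diagonal operator whose entry at $\delta_{u,i}$ is at most
\[
\sum_j\sum_{\substack{Q\ni u\\ \text{of type }(i,j)}}\sum_{v\in Q}\frac{P_Q(u,v)}d\cdot\frac{\alpha_j(v)+2\eta}{\beta(v)}
\le\sum_j\Big(\frac{\alpha_j(u)}{\beta(u)}+\eta+\frac{2\eta}{\beta_*}\Big).
\]
By \eqref{E:eta}, $\|Ra^{1/2}\|\le\kappa+\theta$. Hence
\begin{equation}\label{E:R}
\|R\xi\|\le(\kappa+\theta)\|\xi\|+(k/\beta_*)^{1/2}\|(1-a^{1/2})\xi\| .
\end{equation}

\smallskip\noindent\textit{Step 5: conclusion.}
Since $\|b\|\le1$ and $1-\kappa-4\theta=4\theta$, the estimates \eqref{E:Sigma}--\eqref{E:R} give
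\[
\|b^{1/2}x\xi\|+(k/\beta_*)^{1/2}\|(1-a^{1/2})\xi\|+\|h_0^{1/2}\xi\|\ge4\theta\|\xi\| .
\]
Thus $\langle T\xi,\xi\rangle\ge5\theta^2\|\xi\|^2$, and Lemma~\ref{L:local} gives $T\ge4\theta^2$. As $(1-a^{1/2})a_0=0$, it follows that
\[
4\theta^2a_0^2\le a_0x^*bxa_0+a_0(h_0\otimes1_k)a_0 .
\]
Therefore $a_0\precsim b\oplus(h_0\otimes1_k)$.
\end{proof}

We first use the case $Z=Y$ to extend Proposition~\ref{P:clopen} from $Y$ to $X$.

\begin{prop}\label{P:open}
Let $r$ be a nonzero positive matrix over $A$ and let $n\in\Nb$. There is $\delta>0$ such that $(h-\frac12)_+\otimes1_n\precsim r$ for every $h\in C(X,[0,1])$ satisfying $\nu(h)<\delta$ for all $\nu\in M_G(X)$.
\end{prop}

\begin{proof}
Replacing $r$ by each of $n$ orthogonal nonzero elements of its hereditary subalgebra, we may assume that $n=1$. By Lemma~\ref{L:sparse} there are disjoint nonempty clopen sets $V,V'\subseteq Y$ with $1_V\oplus1_{V'}\precsim r$. Choose a finite $S_0$ with $S_0V=Y$, and put
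\[
c=|S_0|^{-2},\qquad y=\sum_{s\in S_0}u_s1_V,\qquad b=c\,yy^*.
\]
Then $b$ is a positive contraction, $b\precsim1_V$, and $E(b)=c\sum_{s\in S_0}1_{sV}\ge c$. Let $\delta=c/4$.

Given $h$, put $f=\min(1,2h)$. Then $f(h-\frac12)_+=(h-\frac12)_+$, and $\nu(f)<c/2$ for all $\nu\in M_G(X)$. By Lemma~\ref{L:transport} and \eqref{E:spread}, we can spread $f$ to a matrix $a'\in M_k(A)$ with $\trE(a')\le c/2$. For $s\neq t$, the entry $a'_{st}=u_sh_s^{1/2}fh_t^{1/2}u_t^*$ has zero expectation. So if $a$ is the conjugate of $a'$ by the $k\times k$ Fourier matrix, then
\[
E(a_{jj})=\frac1k\trE(a')\le\frac c{2k}\qquad(1\le j\le k).
\]
Let $a_0$ be the image of $(h-\frac12)_+$ under the same two operations. Then $aa_0=a_0$.

We can now apply Proposition~\ref{P:modulo} with the \emph{constant} bounds $\alpha_j=c/(2k)$ and $\beta_1=c$, and hence with $Z=Y$. For any $\eps>0$ it gives $h'\in C(Y,[0,1])$ with $\nu(h')<\eps$ for all $\nu\in M_G(Y)$ and $a_0\precsim b\oplus((h'-\frac12)_+\otimes1_k)$. Choose a clopen set $W$ with $\{h'\ge\frac12\}\subseteq W\subseteq\{h'>\frac14\}$, so that $\nu(W)<4\eps$.

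Divide $V'$ into $k$ nonempty clopen sets and apply Proposition~\ref{P:clopen} to each. For sufficiently small $\eps$ this gives $1_W\otimes1_k\precsim1_{V'}$. Hence $a_0\precsim1_V\oplus1_{V'}\precsim r$.
\end{proof}

\section{Pure crossed products and regularity}\label{S:main}

Throughout this section $G$ is exact and nonamenable.

\subsection{Cantor factors}

\begin{thm}\label{T:Cantor}
If $G\curvearrowright X$ factors onto a free Cantor action, then $A$ has strict comparison with respect to its traces.
\end{thm}

\begin{proof}
Let $a,b$ and $\eps$ be as in Lemma~\ref{L:reserve}, and let $a_0,a_1,b_1,r$ be given by that lemma. It suffices to prove $a_0\precsim b_1\oplus r$.

The function $\trE(b_1)$ is nonzero. By minimality and \eqref{E:spread}, spreading $b_1$ along a suitable constant partition of unity makes $\trE(b_1)$ strictly positive. We still have $\nu(\trE(a_1))<\nu(\trE(b_1))$ for all $\nu\in M_G(X)$. By Lemma~\ref{L:transport}, we can spread $a_0$ and $a_1$ so that $\trE(a_1)<\trE(b_1)$ everywhere. Cuntz classes and the relation $a_1a_0=a_0$ are unchanged.

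Let $n$ be the size of the resulting matrix $a_1$, and let $\delta$ be given by Proposition~\ref{P:open} for $r$ and $n$. Apply Proposition~\ref{P:modulo} to $a_1$ and $b_1$ with $Z=X$ and tolerance $\delta$, taking the expectations of the diagonal entries as bounds. We obtain
\[
a_0\precsim b_1\oplus\big((h-\tfrac12)_+\otimes1_n\big)\precsim b_1\oplus r.\qedhere
\]
\end{proof}

\subsection{Finite-dimensional factors}
Let $\pi:X\to Y$ be a factor map onto a free action, where $Y$ is no longer assumed to be zero-dimensional. Let $\mathcal B$ be a countable base for $Y$. The map
\[
x\mapsto\big(1_U(s\pi(x))\big)_{(U,s)}\in\{0,1\}^{\mathcal B\times G}
\]
is equivariant for the right shift. Let $X'$ be a minimal subset of the closure of its graph, and let $Y'$ be the projection of $X'$ to the second coordinate. The space $X'$ maps onto $X$ by minimality. For $(x,\zeta)\in X'$ we have
\begin{equation}\label{E:coding}
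\zeta(U,s)=1_U(s\pi(x))\quad\text{whenever }s\pi(x)\notin\partial U .
\end{equation}
In particular $\zeta$ determines $\pi(x)$, so the action on $Y'$ is free. Thus Theorem~\ref{T:Cantor} applies to $A'=C(X')\rtimes_\lambda G$, which contains $A$.

To return from $A'$ to $A$, we must absorb the boundaries. Call a closed set $C\subseteq Y$ \emph{thin} if the number of its points in an orbit is bounded. Translates and finite unions of thin sets are thin. By a theorem of Szab\'o \cite[Theorem~3.8]{Sza15}, a free action of a countably infinite group on a finite-dimensional compact metrisable space has a base of open sets with thin boundaries.

\begin{lemma}\label{L:thin}
Suppose that $D=\dim Y<\infty$. Let $C\subseteq Y$ be thin, let $r$ be a nonzero positive matrix over $A$, and let $k\in\Nb$. There is $\psi\in C(Y,[0,1])$ with $\psi=1$ on $C$ and $\psi\otimes1_k\precsim r$.
\end{lemma}

\begin{proof}
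Suppose that each orbit meets $C$ in at most $n$ points. We claim that, for every finite symmetric $K\subseteq G$ containing $e$, the set $C$ is covered by $n^2(D+1)$ open $K$-free sets.

Join $v,v'\in C$ when $v'\in Kv$. The set $C_j$ of points whose component has at least $j$ elements is closed, and $C_{n+1}=\emptyset$. Suppose that $C_{j+1}$ has already been covered, by open sets with union $U$. Let $H$ be the union of the components meeting $C_j\setminus U$. Each of these has exactly $j$ points.

The component of $v\in H$ has the form $Tv$, where $T$ is one of the finitely many $K$-connected $j$-element subsets of $K^n$ containing $e$. It equals $Tv$ precisely when $Tv\subseteq C$, which is a closed condition. It follows that $H$ is compact and that $T$ is a locally constant function of $v\in H$. So collapsing the components defines a $j$-sheeted covering map from $H$ onto a compact metrisable space of dimension at most $D$.

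By Ostrand's theorem, this space is a union of $D+1$ closed sets, each a finite disjoint union of closed sets over which the covering is trivial. Hence $H$ is a union of $j(D+1)$ closed sets, each meeting every component at most once. These sets are $K$-free, and so have $K$-free open neighbourhoods. Descending induction on $j$ proves the claim.

Now choose $kn^2(D+1)$ orthogonal nonzero positive elements in the hereditary subalgebra of $r$, and a set $K$ satisfying Lemma~\ref{L:sparse} for all of them. Let $\psi$ be the sum of a partition of unity for $C$ subordinate to the cover given by the claim.
\end{proof}

\subsection{The main results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The action on $X$ is free, since it has a free factor $Y$. Construct $X'$ and $A'$ as above from a base with thin boundaries. Let $a,b,\eps$ and $a_0,a_1,b_1,r$ be as in Lemma~\ref{L:reserve}. Every tracial state $\tau$ on $A'$ restricts to one on $A$, so
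\[
d_\tau(a_0)\le\tau(a_1)<\tau(b_1)\le d_\tau(b_1).
\]
By Theorem~\ref{T:Cantor}, $a_0\precsim b_1$ over $A'$. Choose a finite sum $y=\sum_tu_tf_t\in M_k(A')$ with $\|y^*b_1y-a_0\|\le\eps$. By the Stone--Weierstrass theorem, we may assume that the entries of the $f_t$ are polynomials in elements of $C(X)$ and finitely many coordinates $\zeta(U,s)$.

The union $C$ of the corresponding sets $s^{-1}\partial U$ is thin. Take $\psi$ from Lemma~\ref{L:thin} and put $\chi=(1-\psi)^{1/2}$. Since $\chi$ vanishes on $C$, equation \eqref{E:coding} shows that $y\chi\in M_k(A)$. Hence $(\chi a_0\chi-\eps)_+\precsim b_1$ over $A$. Writing
\[
a_0=a_0^{1/2}\chi^2a_0^{1/2}+a_0^{1/2}\psi a_0^{1/2},
\]
we conclude that
\[
(a-2\eps)_+=(a_0-\eps)_+\precsim(\chi a_0\chi-\eps)_+\oplus(\psi\otimes1_k)\precsim b_1\oplus r\precsim b .
\]
As $\eps$ was arbitrary, $a\precsim b$. So $A$ has strict comparison with respect to its traces, and in particular is purely infinite if $M_G(X)=\emptyset$. The remaining assertions follow from Theorem~\ref{T:known}.
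\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:selfless}]
Since the action is free and uniquely ergodic, $A$ has a unique tracial state. By Theorems~\ref{T:main} and~\ref{T:known}, $A$ is selfless, has stable rank one, and has no other quasitracial state. A simple unital C$^*$-algebra with stable rank one, strict comparison, and a trace as its only quasitracial state has real rank zero if it contains the continuous functions on the Cantor set unitally \cite[Proposition~6.1]{Bel26}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:almost}]
Construct $X'$ with $Y=X$ and any countable base. It has a free Cantor factor, so Theorem~\ref{T:main} applies. By \eqref{E:coding}, the map $X'\to X$ is one-to-one over every point whose orbit avoids the boundaries of the basic open sets. These points form a residual set.
\end{proof}

\section{Infinite-dimensional extensions of Cantor actions}\label{S:examples}

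We now show that Theorem~\ref{T:main} applies to actions with nearly as many free parameters as a full shift, and that such actions are counterexamples when the group is amenable. The construction and the obstruction are those of Giol and Kerr \cite{GioKer10}, adapted to an arbitrary base. Every countably infinite group has a free minimal Cantor action with an invariant measure \cite{Ele21}.

\begin{prop}\label{P:extension}
Let $G\curvearrowright Y$ be a free minimal Cantor action, let $M$ be a nonempty compact metrisable space, and let $\eps>0$. There are an open set $O\subseteq Y$, with $\nu(O)\le\eps$ for all $\nu\in M_G(Y)$, and a locally constant map $\varphi:O\to M$, such that the action $s(y,\omega)=(sy,\omega(\,\cdot\,s))$ on
\[
X=\{(y,\omega)\in Y\times M^G:\omega(t)=\varphi(ty)\text{ whenever }ty\in O\}
\]
is minimal.
\end{prop}

\begin{proof}
Enumerate the triples $(B,K,(m_t)_{t\in K})$, where $B\subseteq Y$ is nonempty and clopen, $K\subseteq G$ is finite, and the $m_t$ lie in a fixed countable dense subset of $M$. We define $\varphi$ on increasing clopen sets $O_n$, starting with $O_0=\emptyset$.

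Consider the $n$th triple. If no point $y\in B$ has $Ky\cap O_{n-1}=\emptyset$, put $O_n=O_{n-1}$. Otherwise choose a clopen neighbourhood $B'\subseteq B$ of such a point, so that the sets $tB'$, $t\in K$, are disjoint from each other and from $O_{n-1}$. By freeness we can arrange that their total measure is at most $2^{-n}\eps$ for every invariant measure. Add these sets to $O_{n-1}$ to form $O_n$, and put $\varphi=m_t$ on $tB'$. Let $O=\bigcup_nO_n$. Then $X$ is closed and invariant.

Consider a basic neighbourhood of a point $(y,\omega)\in X$, which restricts $y$ to a clopen set $B$ and restricts the coordinates in a finite set $K_0$. Put $K=\{t\in K_0:ty\notin O\}$. Shrink $B$ so that, for $t\in K_0\setminus K$, we have $tB\subseteq O$ and $\varphi$ is constant on $tB$. For $t\in K$, choose $m_t$ close to $\omega(t)$.

Since $Ky\cap O=\emptyset$, a set $B'$ was chosen at the stage corresponding to $(B,K,(m_t))$. Every point of $X$ lying over $B'$ belongs to the given neighbourhood. As $Y$ is minimal, every orbit in $X$ contains such a point.
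\end{proof}

The fibre of $X$ over $y$ is the product $M^{\{t\,:\,ty\notin O\}}$. Every invariant measure on $Y$ lifts to $X$, by choosing the free coordinates independently with a common law.

\begin{proof}[Proof of Theorem~\ref{T:char}]
Theorem~\ref{T:main} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is immediate. Suppose that $G$ is amenable. Let $X$ be given by Proposition~\ref{P:extension} with $M=S^2\times S^2$ and $\eps=1/4$, and let $A=C(X)\rtimes_\lambda G$. Let $q\in M_4(C(M))$ be the rank two projection representing the product of the two Hopf bundles, and put $b(y,\omega)=q(\omega(e))$. Every quasitracial state on $A$ takes the value $2$ on $b$. So strict comparison would give $1\precsim b$.

In that case there is a column $x=bx\in M_{4\times1}(A)$, with propagation in some finite set $S$, such that $x^*x\ge1/2$. Choose a F\o lner set $\Omega$ with $|S\Omega|<2|\Omega|$. By averaging over an invariant measure, we find $y\in Y$ such that
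\[
J=\{t\in S\Omega:ty\notin O\}\quad\text{satisfies}\quad|J|\ge\tfrac34|S\Omega| .
\]
Letting the coordinates in $J$ vary and fixing the others gives a copy of $M^J$ in $X$. For $z$ in this copy, restrict $x$ to $\ell^2(\Omega z)$. This defines an injective bundle map over $M^J$ from the trivial bundle of rank $|\Omega|$ to $\bigoplus_{t\in S\Omega}q(\omega(t))$.

The latter bundle has rank $2|S\Omega|$ and nonzero Chern class $c_{2|J|}$. Therefore $2|J|\le2|S\Omega|-|\Omega|$. This gives $|S\Omega|\ge2|\Omega|$, a contradiction. Hence (iii) fails.
\end{proof}

The finite-dimensional factor is used to choose the forests and to round the matchings continuously. Exactness is used to disregard long cycles. We do not know whether either is necessary.

\begin{question}
Is the reduced crossed product of every free minimal action of a countable nonamenable group on a compact metrisable space pure?
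\end{question}

\begin{thebibliography}{99}

\bibitem{AbeWei13} M. Ab\'ert and B. Weiss, \emph{Bernoulli actions are weakly contained in any free action}, Ergodic Theory Dynam. Systems \textbf{33} (2013).

\bibitem{Bel26} J. Bell, \emph{Selfless nonnuclear crossed products}, arXiv:2609.34011.

\bibitem{BelGefKer25} J. Bell, S. Geffen, and D. Kerr, \emph{Stable rank one in nonnuclear crossed products}, arXiv:2511.20132.

\bibitem{Ber23} A. Bernshteyn, \emph{Probabilistic constructions in continuous combinatorics and a bridge to distributed algorithms}, Adv. Math. \textbf{415} (2023).

\bibitem{BolPra26} P. Boldrini and A. Prasad, \emph{Topologically free minimal actions without dynamical comparison}, arXiv:2607.01896.

\bibitem{BowKunSab21} M. Bowen, G. Kun, and M. Sabok, \emph{Perfect matchings in hyperfinite graphings}, arXiv:2106.01988.

\bibitem{Ele21} G. Elek, \emph{Free minimal actions of countable groups with invariant probability measures}, Ergodic Theory Dynam. Systems \textbf{41} (2021).

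\bibitem{EleTim26} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem{GabLyo09} D. Gaboriau and R. Lyons, \emph{A measurable-group-theoretic solution to von Neumann's problem}, Invent. Math. \textbf{177} (2009).

\bibitem{Gar26} E. Gardella, \emph{Classifiability of crossed products}, arXiv:2610.06586.

\bibitem{GioKer10} J. Giol and D. Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010).

\bibitem{GlaLiu26} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem{GouRob26} M. Gould and L. Robert, \emph{Regularity and selfless cp maps}, arXiv:2610.34000.

\bibitem{HaaPis93} U. Haagerup and G. Pisier, \emph{Bounded linear operators between C$^*$-algebras}, Duke Math. J. \textbf{71} (1993).

\bibitem{Lin25} H. Lin, \emph{Strict comparison and stable rank one}, arXiv:2301.09250.

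\bibitem{LiuMaWu26} C. Liu, X. Ma, and J. Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

\bibitem{NgRob16} P. W. Ng and L. Robert, \emph{Sums of commutators in pure C$^*$-algebras}, M\"unster J. Math. \textbf{9} (2016).

\bibitem{Ope26} OpenAI, \emph{Radius of comparison equals half the mean dimension}, preprint, 2026, github.com/openai/math.

\bibitem{Oza00} N. Ozawa, \emph{Amenable actions and exactness for discrete groups}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{330} (2000).

\bibitem{Oza25} N. Ozawa, \emph{Proximality and selflessness for group C$^*$-algebras}, arXiv:2508.07938.

\bibitem{Rob26} L. Robert, \emph{Strict comparison and selflessness}, arXiv:2609.15776.

\bibitem{Sak14} H. Sako, \emph{Property A and the operator norm localization property for discrete metric spaces}, J. Reine Angew. Math. \textbf{690} (2014).

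\bibitem{Sza15} G. Szab\'o, \emph{The Rokhlin dimension of topological $\Zb^m$-actions}, Proc. Lond. Math. Soc. \textbf{110} (2015).

\bibitem{Thi26} H. Thiel, \emph{Ranks of operators and pureness of C$^*$-algebras}, arXiv:2610.06761.

\bibitem{Tho16} A. Thom, \emph{The expected degree of minimal spanning forests}, Combinatorica \textbf{36} (2016).

\bibitem{Toy26} R. Toyota, \emph{Relative norm averaging property and selflessness of almost periodic actions}, arXiv:2610.35644.

\end{thebibliography}

\end{document}
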